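\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\overline{X}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}

\title{Comparison isomorphisms for closed algebraic $1$-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the comparison of isomorphisms conjecture of Kontsevich and Soibelman,
in its formulation by periods, for a closed algebraic $1$-form on a smooth
quasi-projective variety of any dimension. The zeros, poles and periods of the
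form are arbitrary. In each non-Stokes direction, the expansion of a twisted
cycle in Lefschetz thimbles converges. The resulting thimble periods agree with
the local stationary phase integrals up to exponentially small terms. A variant
of the conjecture had been proved by Shamoto for a class of forms on curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth quasi-projective complex variety of dimension $n$,
with a closed algebraic $1$-form $\alpha\neq0$. Choose a smooth projective
compactification $\bX$ with simple normal crossing boundary $D=\bigcup D_i$ such
that, in local coordinates adapted to $D$,
\begin{equation}\label{good}
\alpha=d\varphi+\sum c_i\,\frac{dz_i}{z_i},\qquad
\text{$\varphi$ holomorphic or $\varphi=z^{-m}\cdot(\text{unit})$}.
\end{equation}
This is possible: on any normal crossing compactification the local meromorphic
functions $\varphi$ differ by holomorphic ones, so their indeterminacy can be
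resolved globally. Let $P$ be their polar divisor and $D_v$ its support. The
other components of $D$ form $D_{\log}$ (if $c_i\ne0$) and $D_h$ (if $c_i=0$).
The zero set $Z$ of $\alpha$, as a section of $\Omega^1_{\bX}(\log D)(P)$, is
compact and disjoint from $D_v\cup D_{\log}$. On a neighbourhood $U$ of $Z$ one
has $\alpha=df$, with $f$ holomorphic and $f|Z=0$.

Kontsevich and Soibelman \cite{KS2} attach four cohomology theories to the
connections $d-\alpha/t$. They are related by comparison isomorphisms
\begin{equation}\label{square}
\begin{CD}
H_{\rm dR,\,glob} @>\text{periods}>> H_{\rm Betti,\,glob}\\
@V\text{completion}VV @VV\text{thimbles}V\\
H_{\rm dR,\,loc} @>\text{stationary phase}>> H_{\rm Betti,\,loc}\,.
\end{CD}
\end{equation}
We describe them in a fixed degree $k$, using homology on the Betti side.

Let $\Gamma\subset\C$ be the finitely generated group of integrals of $\alpha$
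over $1$-cycles of $\bX\setminus(D_v\cup D_{\log})$ relative to $Z$. The germs of
primitives of $\alpha$ whose continuations take values in $\Gamma$ on $Z$ form a
Galois covering $\hX\to X$ with group $\Gamma$. (If $Z=\emptyset$, use a base
point instead.) It carries a function $F$ with $dF=\alpha$. The deck
transformation $q^\gamma$ adds $\gamma$ to $F$. Over $U$ the sheets are indexed
by $\gamma\in\Gamma$, with $F=f+\gamma$. We write $\wh O\subset\hX$ for the
preimage of $O\subset X$.

\begin{enumerate}
\item The \emph{global de Rham cohomology} is the finitely generated
$\C[t]$-module
$$\mathcal H^k=\mathbb H^k\big(\bX,(\Omega^\bullet_{\bX}(\log D)(\bullet P)[t],\
td-\alpha\wedge)\big).$$
Its $t$-adic completion, which only depends on a neighbourhood of $Z$, is the
\emph{local de Rham cohomology}. We represent a class by a Dolbeault cocycle and
multiply the $(p,q)$-component by $t^{-p}$. This gives a smooth form $\omega$ on
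$X$ such that $e^{-F/t}\omega$ is closed.

\item The \emph{global Betti homology} $H$ is the rapid decay homology of $\hX$,
a finitely generated $\C[\Gamma]$-module. Substituting
$q^\gamma\mapsto e^{-\gamma/t}$ in its chain complex gives the rapid decay
homology $H^{\rm rd}_k(t)$ of \cite{Hi}. A class $z\in H$ has periods
$\int_ze^{-F/t}\omega$.

\item The \emph{local Betti homology} $V$ is the homology, with complex
coefficients, of a Milnor tube of $f$ around $Z$ relative to the fibre
$f=\delta e^{i\theta}$. Put $\mu=\mu_k=\dim V$. If $c_v$ is a chain representing
$v\in V$, the lower arrow of \eqref{square} is the asymptotic expansion of
$\int_{c_v}e^{-f/t}\omega$ for $t\to0$ (compare \cite{Ma,Ph,SS}).
\end{enumerate}

A direction $\theta$ is \emph{non-Stokes} if $\Gamma\cap e^{i\theta}\R=\{0\}$.
Then $c_v$ can be prolonged over the ray $e^{i\theta}\R_{>0}$ to an infinite
thimble $T(v)$. Every $z\in H$ has a formal expansion
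$z=\sum_\gamma q^\gamma T(v_\gamma(z))$, which is constructed in
Section~\ref{sec:nov}. The map
$$\kappa(z)=\sum_{\gamma\in\Gamma}v_\gamma(z)\,q^\gamma,\qquad v_\gamma(z)\in V,$$
is the homological form of the right vertical arrow.

The upper arrow of \eqref{square} is analytic in $t$. The left and lower arrows
are formal in $t$, and the right arrow is formal in the exponentials
$e^{-\gamma/t}$. The \emph{comparison of isomorphisms conjecture}
\cite[Conj.~4.7.1]{KS2} predicts that the diagram commutes after passing to
asymptotic expansions. For exact $\alpha$ there are finitely many critical
values, and this is the classical method of steepest descent \cite{Ph}. In
general $\Gamma$ can be dense in $\C$, and a thimble can return arbitrarily close
to $Z$ infinitely often. Kontsevich and Soibelman constructed the right arrow
over non-archimedean coefficients and proved that the associated wall-crossing
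structure is analytic. Shamoto \cite[Thm.~5.15, Rem.~5.16]{Sh} proved a variant
of the conjecture for a class of forms on curves and left the higher dimensional
case open.

Consider first the example $X=\C^*$, $\alpha=dx-dx/x$ and $\theta=0$. Here
$f=x-1-\log x$, $\Gamma=2\pi i\Z$, and the thimble is the positive real axis.
The Hankel contour $z$ satisfies $\kappa(z)=(1-q^{2\pi i})v$, up to a unit.
Dividing its period for $\omega=dx/x$ by $1-e^{-2\pi i/t}$, one gets
$$\int_0^\infty e^{-f/t}\,\frac{dx}{x},$$
which is Euler's integral for the Gamma function. The commutativity of
\eqref{square} is Stirling's expansion. Our main result is the general case.

\begin{thm}\label{main}
Let $\theta$ be a non-Stokes direction and $0<\eta<\pi/2$. The following holds
on the sector $|\arg t-\theta|\le\pi/2-\eta$, $0<|t|<t_0$, for some $t_0>0$.
\begin{enumerate}
\item For every $z\in H$ the series
$\kappa_t(z)=\sum_\gamma v_\gamma(z)e^{-\gamma/t}$ converges absolutely. If
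$c_i/t\notin\Z$ for all components of $D_{\log}$, then $\kappa_t$ induces an
isomorphism $H_k^{\rm rd}(t)\to V$.
\item For every $\omega\in\mathcal H^k$ there is a unique holomorphic function
$I(\omega,t)$ with values in $V^*$ such that
$$\int_ze^{-F/t}\omega=\langle I(\omega,t),\kappa_t(z)\rangle
\quad\text{for all $z\in H$}.$$
\item There is $c>0$ such that, for all $v\in V$,
$$\langle I(\omega,t),v\rangle=\int_{c_v}e^{-f/t}\omega+O(e^{-c/|t|}).$$
\end{enumerate}
\end{thm}

So $I(\omega,t)$ is the image of $\omega$ under the upper and right arrows of
\eqref{square}. By (3), its asymptotic expansion is the image of $\omega$ under
the other two arrows.

\begin{rem}
The set $Z$ may be singular, have positive dimension and meet $D_h$. No
Diophantine condition is imposed on $\theta$. Every ray in the $t$-plane, Stokes
or not, lies inside one of the sectors of the theorem. Convergence in (1) is a
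statement about homology classes. We do not claim that the integral over a
particular infinite chain representing $T(v)$ converges absolutely.
\end{rem}

As a complement, we show that the de Rham side is a vector bundle at $t=0$. For
a proper function this is the Barannikov--Kontsevich theorem, see \cite{Sab}.

\begin{thm}\label{degen}
The module $\mathcal H^k$ has rank $\mu_k$ and no $t$-torsion, and
$$\dim\mathbb H^k\big(\bX,(\Omega^\bullet_{\bX}(\log D)(\bullet P),\alpha\wedge)\big)
=\mu_k .$$
\end{thm}

Section~\ref{sec:nov} contains the Morse--Novikov theory that we need. Its ideas
go back to \cite{No}, see also \cite{Pa,KS2}. We give proofs because we need it
in \emph{all} directions. In Section~\ref{sec:per} we use flatness of the Novikov
ring to approximate thimbles by finite cycles near every direction. The
transition matrices between these cycles are rational. The thimble expansions
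then solve a Riemann--Hilbert problem with convergent data, and a Wiener--Hopf
type estimate proves their convergence. Related factorization problems underlie
the analyticity results of \cite{KS1}. The last section deduces
Theorem~\ref{degen} from Saito's theory of mixed Hodge modules.

\section{Comparison for Novikov homology}\label{sec:nov}

Fix real analytic Hermitian metrics on $\Omega^1_{\bX}(\log D)(P)$ and on the
$\mathcal O(D_i)$, with $|s_i|\le1$ for the canonical sections $s_i$. We stratify
$\bX$ by $D$. For $\psi\in\R$ put $h_\psi(w)=\re(e^{-i\psi}w)$.

Let $r=|\alpha|^2$. By curve selection we can choose $0<\delta\ll r_0\ll1$ such
that $\{r\le r_0\}\subset U$ and $(f,r)$ is a submersion on all strata near
$$W=\{r=r_0,\ |f|\le\delta\}.$$
Put $N=X\cap\{r<r_0,\ |f|\le\delta\}$. By Thom's isotopy lemma, $f|N$ is a locally
trivial fibration over the punctured disc. The groups
$$V=H_k\big(N,N\cap f^{-1}(\delta e^{i\theta})\big),\qquad\theta\in\R,$$
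do not change when $\delta$ decreases, and we identify them by parallel transport.
We view $N$ as a subset of the sheet $\gamma=0$ of $\hX$.

The sheaf of real analytic functions on $\bX$ is acyclic. So there is a function
$\Phi:\bX\setminus D_v\to\C$ such that, in each chart \eqref{good},
$\Phi-\varphi$ extends real analytically.

\begin{lem}\label{field}
For every $\chi\in\R$ there is a smooth section $\xi_\chi$ of $T_{\bX}(-\log D)$,
regarded as a real vector field, with the following properties for some $c>0$.
\begin{enumerate}
\item $\alpha(\xi_\chi)=\lambda e^{i\chi}$, where $\lambda\ge0$ is smooth on $\bX$,
vanishes exactly on $Z$ and equals $1$ near $D_v\cup D_{\log}$.
\item $\xi_\chi r=0$ near $W$.
\item Near $D_v$ one has $|\xi_\chi\Phi|>c$ and $|\arg(\xi_\chi\Phi)-\chi|<\pi/6$.
\item Let $D_+$, resp.\ $D_-$, be the union of the components of $D_{\log}$ with
$h_\chi(c_i)<0$, resp.\ $h_\chi(c_i)>0$. Put
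$\rho_\pm=\prod_{D_i\subset D_\pm}|s_i|$. Then $\xi_\chi\log\rho_+<-c$ near $D_+$
and $\xi_\chi\log\rho_->c$ near $D_-$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x\in D_v\cup D_{\log}$. If $x\in D_v$, choose coordinates in which
$\varphi-z^{-m}$ is holomorphic, with $m_1>0$, and put
$\nu_0=-z^mz_1\partial_1/m_1$. Otherwise put $\nu_0=0$. Let
$$\nu=\nu_0+\sum_{x\in D_i\subset D_{\log}}c_i^{-1}z_i\partial_i .$$
Then $\alpha(\nu)$ is holomorphic and its value at $x$ is a positive integer. As an
ordinary vector field, $\nu$ vanishes at $x$. Hence $e^{i\chi}\nu/\alpha(\nu)$
satisfies (1), (3) and (4) on a small chart, which we choose to meet only the
components of $D$ through $x$.

Near $W$, the map $(df,dr)$ is surjective on $T_{\bX}(-\log D)$, so we can solve
$df(\xi)=e^{i\chi}$, $dr(\xi)=0$. Elsewhere take the metric dual of
$e^{-i\chi}\alpha$. All conditions are convex, so a partition of unity glues these
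fields.
\end{proof}

By (3) for $\chi=0$ and $\chi=\pi/2$, the proper map $\Phi$ is a submersion on all
strata over $\{|w|\ge R_0\}$, for some $R_0$. So it is a fibration there. Put
$$B_\chi=X\cap\{h_\chi\circ\Phi>R\},\qquad R\gg0 .$$
Then $H=H_k(\hX,\wh B_\chi)$. This is independent of $R$, and we identify the
groups for different $\chi\in\R$ by parallel transport.

The flow of $\xi_\chi$ is complete, preserves $X$ and lifts to $\hX$. It moves $F$
in the direction $e^{i\chi}$. We use two elementary facts repeatedly.

\begin{enumerate}
\item[(A)] Let $O'\subset O$ be forward invariant sets, with $O'$ open in $O$. If
every trajectory in $O$ enters $O'$, then $H_*(O,O')=0$. Indeed, a compact subset
of $O$ is carried into $O'$ in finite time.
\item[(B)] If $F$ is bounded on a forward trajectory, then the trajectory
approaches $Z$ inside a single sheet $\gamma$, and $F\to\gamma$. Indeed, $\lambda$
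is integrable and Lipschitz along the trajectory, so it tends to $0$.
\end{enumerate}

For a function $\ell:\C\to\R$ write $\hX(\ell>a)=\{\ell\circ F>a\}$. We now fix a
non-Stokes direction and rotate $\alpha$ so that $\theta=0$. Call $\ell$
\emph{admissible} if $\ell(w)=\re w+u(\im w)$ with $u$ Lipschitz. For
$|\psi|<\pi/2$ the function $h_\psi/\cos\psi$ is admissible, and so is the maximum
of two such functions.

\begin{defi}[Thimbles]
Let $\ell$ be admissible, $a<b$, $\gamma\in\Gamma$ with $\ell(\gamma)>a$, and
$v\in V$. Put $Y=F^{-1}(\gamma+\R_{>0})$. Represent $v$ by a chain $c_v$ over a
disc so small that $q^\gamma c_v\subset\hX(\ell>a)$, with boundary over a positive
real number. By (A), (B) and $\Gamma\cap\R=\{0\}$, we have
$H_*(Y,Y\cap\hX(\ell>b))=0$. So the class of $q^\gamma c_v$ in
$H_k(\hX(\ell>a),Y)$ determines a class
$$q^\gamma T(v)\in H_k\big(\hX(\ell>a),\hX(\ell>b)\big).$$
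\end{defi}

These classes are compatible with inclusions of such pairs, and they vanish if
$\ell(\gamma)>b$.

\begin{prop}\label{morse}
For $\ell$ admissible and $-\infty\le a<b<\infty$, the thimbles give an
isomorphism
$$\bigoplus_{a<\ell(\gamma)\le b}Vq^\gamma\ \xrightarrow{\ \sim\ }\
H_k\big(\hX(\ell>a),\hX(\ell>b)\big).$$
\end{prop}

\begin{proof}
Assume first $b-a<\delta/4$. Let
$$Q=\{|\re w|<\delta/2,\ |\im w|<\delta_1\},$$
where $\delta_1<\delta/2$ is so small that $u$ varies by less than $\delta/4$ on
intervals of length $\delta_1$. For $a<\ell(\gamma)\le b$, let $Q_a^\gamma$ and
$Q_b^\gamma$ be the parts of $Q$ where $\ell(\gamma+w)$ exceeds $a$ and $b$. Both
are open topological discs, and $0\in Q^\gamma_a\setminus Q^\gamma_b$. The right
end of every horizontal segment of $Q$ lies in $Q_b^\gamma$.

Put $N_\gamma=q^\gamma(N\cap f^{-1}Q^\gamma_a)$. By Lemma~\ref{field}(2), the open
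set
$$\hX(\ell>b)\cup\bigcup_{a<\ell(\gamma)\le b}N_\gamma$$
is forward invariant under $\xi_0$. By (B), every trajectory in $\hX(\ell>a)$
enters it. By (A) and excision, the homology in question is
$$\bigoplus_{a<\ell(\gamma)\le b}
H_k(N\cap f^{-1}Q^\gamma_a,\ N\cap f^{-1}Q^\gamma_b).$$
Since $f|N$ is a fibration outside $0$, each summand is $V$, and $q^\gamma T(v)$
corresponds to $v$.

For general finite $a<b$, subdivide the interval and argue by induction, in all
degrees at once. The connecting maps in the exact sequences of triples vanish,
because the thimble classes lift. The case $a=-\infty$ is the direct limit.
\end{proof}

The \emph{Novikov ring} $\Lambda_\psi$ consists of the series
$\sum a_\gamma q^\gamma$ which have, for each $b$, only finitely many terms with
$h_\psi(\gamma)\le b$. It is a domain. Proposition~\ref{morse} gives
\begin{equation}\label{limit}
\varprojlim_b H_k\big(\hX,\hX(h_\psi>b)\big)\simeq V\otimes\Lambda_\psi ,
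\end{equation}
with surjective transition maps. This holds for \emph{every} $\psi\in\R$, if one
uses the thimbles of a non-Stokes direction at distance less than $\pi/2$ from
$\psi$.

\begin{defi}[Thimble expansion]
An open set $O\subset X$ is a \emph{$\chi$-exit set} if it is forward invariant
under $\xi_\chi$ and $\lambda=1$ on $O$. Suppose that
\begin{equation}\label{range}
|\psi|<\pi/2\quad\text{and}\quad|\psi-\chi|<\pi/2 .
\end{equation}
By (A) and excision,
\begin{equation}\label{exit}
H_k\big(\hX,\hX(h_\psi>b)\big)\simeq H_k\big(\hX,\wh O\cup\hX(h_\psi>b)\big).
\end{equation}
So \eqref{limit}, with the thimbles of direction $0$, assigns to
$z\in H_k(\hX,\wh O)$ a series $\kappa(z)\in V\otimes\Lambda_\psi$.
\end{defi}

\begin{lem}\label{indep}
The coefficients of $\kappa(z)$ do not depend on $\psi$ in the range
\eqref{range}.
\end{lem}

\begin{proof}
Given $\psi$ and $\psi'$, let $\ell$ be the maximum of $h_\psi/\cos\psi$ and
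$h_{\psi'}/\cos\psi'$. Then \eqref{exit} also holds for $\ell$. Both expansions
map to the image of $z$ in $H_k(\hX,\hX(\ell>b))$. By Proposition~\ref{morse},
their coefficients agree for $\ell(\gamma)\le b$, and $b$ is arbitrary.
\end{proof}

For $R\gg0$ put
$$S_\chi=\{w:\ w\ne Re^{i\chi},\ |\arg(e^{-i\chi}w-R)|<2\pi/3\}.$$
Both $B_\chi$ and $X\cap\Phi^{-1}S_\chi$ are $\chi$-exit sets. If
$|\chi'-\chi|<\pi/6$, the second set contains $B_{\chi'}$, defined with a larger
constant. The inclusion is a homotopy equivalence which realizes parallel
transport. Since $\kappa$ is compatible with these inclusions, all $B_\chi$ with
$|\chi|\le\pi/2$ define the same map $\kappa$ on $H$. This is the map of the
introduction.

Next we construct finite models for \eqref{limit}. Put
$$\Delta=\prod_{D_i\subset D_{\log}}(1-q^{2\pi ic_i})\in\C[\Gamma].$$

\begin{prop}\label{model}
For every $\chi\in\R$ there are a $\chi$-exit set $E\supset X\cap\Phi^{-1}S_\chi$
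and a bounded complex $C$ of finitely generated free $\C[\Gamma]$-modules
computing $H_*(\hX,\wh E)$, such that:
\begin{enumerate}
\item The map $H_*(\hX,\wh B_\chi)\to H_*(C)$ becomes bijective after inverting
$\Delta$.
\item The map from $H_k(C)$ to the limit \eqref{limit} for $\psi=\chi$ extends to
an isomorphism $H_k(C\otimes\Lambda_\chi)\simeq V\otimes\Lambda_\chi$, in every
degree $k$.
\end{enumerate}
\end{prop}

\begin{proof}
For $R\gg0$ and then $0<\varepsilon\ll1$, define the open subsets of $X$
$$E=\Phi^{-1}S_\chi\cup\{\rho_+<\varepsilon\},\qquad
G=\{h_\chi\circ\Phi>-R\}\cap\{\rho_->\varepsilon\}.$$
By Lemma~\ref{field}, $E$ is a $\chi$-exit set. The set $G$ is forward invariant,
and every trajectory enters it.

(1) Let $O$ be $X$ or $X\cap\Phi^{-1}S_\chi$. By excision, it suffices to show that
$O\cap\{\rho_+<\varepsilon\}$ is acyclic for the local system with fibre
$\C[\Gamma][\Delta^{-1}]$. These sets are subanalytic, so we may use cohomology of
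the dual local system $\mathcal L$ instead. For small $\varepsilon$ this is
$H^*(D_+,Rj_*\mathcal L)$, where $j:O\to\bX$ is the inclusion.

Near a point $x\in D_i\subset D_+$, the set $O$ is a product in which one factor is
the punctured $z_i$-disc. For $O=X$ this is clear. In the other case, if
$x\in D_v$, then multiplying $z_1$ by a real analytic unit gives $\Phi=z^{-m}$. If
$x\notin D_v$ and $\Phi(x)\in\overline{S}_\chi$, then $\Phi$ is a submersion on the
stratum of $x$. The monodromy in the punctured disc is $q^{\pm2\pi ic_i}$, and
$1-q^{2\pi ic_i}$ is invertible. So the stalk of $Rj_*\mathcal L$ at $x$ vanishes.

(2) Let $\widetilde X$ be the real oriented blow-up of $\bX$ along the $D_i$. It is
compact, and the covering $\hX\to X$ extends to it. By \eqref{good}, the function
$$F_0=F-\Phi-\sum c_i\log|s_i|$$
is continuous on the extended covering.

On $G\setminus E$ the function $\Phi$ is bounded, and so is $\log|s_i|$ for every
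component of $D_v\cup D_+\cup D_-$. The other components have $h_\chi(c_i)=0$.
Hence
\begin{equation}\label{bounded}
h_\chi(F)-h_\chi(F_0)\quad\text{is bounded on $\wh G\setminus\wh E$}.
\end{equation}
By (A) and excision we also have
\begin{equation}\label{GE}
H_*\big(\hX,\hX(h_\chi>b)\big)\simeq
H_*\big(\wh G\cup\wh E,\ \wh E\cup(\wh G\cap\hX(h_\chi>b))\big).
\end{equation}

Triangulate $\widetilde X$ compatibly with the subanalytic sets $G$ and $E$. The
pair $(G\cup E,E)$ deformation retracts onto a pair of finite subcomplexes of the
barycentric subdivision, with each point moving inside its open simplex. Let $C$
be the relative chain complex of the lifted pair. By (A) it computes
$H_*(\hX,\wh E)$. Let $C_{>b}\subset C$ be spanned by the simplices on which
$h_\chi(F_0)>b$.

The oscillation of $F_0$ on lifted simplices is uniformly bounded. Together with
\eqref{bounded}, this gives maps in both directions between the groups \eqref{GE}
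and $H_*(C/C_{>b})$. They lower $b$ by a constant, and their compositions are the
transition maps. So the two inverse systems are pro-isomorphic, and both satisfy
the Mittag-Leffler condition. Since $C\otimes\Lambda_\chi=\varprojlim C/C_{>b}$,
the claim follows from \eqref{limit}.
\end{proof}

\section{Comparison for exponential periods}\label{sec:per}

We keep the non-Stokes direction $\theta=0$ and fix a basis $v_1,\dots,v_\mu$ of
$V$. Chains are smooth singular chains. We write $\C_t$ for the
$\C[\Gamma]$-module $\C$ on which $q^\gamma$ acts by $e^{-\gamma/t}$.

\begin{lem}\label{finite}
Let $\chi$, $E$ and $C$ be as in Proposition~\ref{model}. There are an open
interval $J\ni\chi$ of length less than $\pi/6$ and classes
$z_1,\dots,z_\mu\in H_k(C)$ with the following properties.
\begin{enumerate}
\item The class $z_j$ is represented by a chain $c_j+c'_j$. Here $c_j\subset N$
represents $v_j$, with boundary over $\delta e^{i\chi}$, and $c_j'$ is a finite
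chain contained in $\hX(h_\psi>0)$ for all $\psi\in J$.
\item For $\arg t\in J$ and $|t|$ small, $H_k(C\otimes\C_t)=H_k(C)\otimes\C_t$, and
this space has dimension $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $\Lambda_\chi$ is flat over $\C[\Gamma]$. To see this, write
$\Gamma=\Gamma_0\oplus\Gamma_1$ with $\Gamma_0=\ker h_\chi$. If $\Gamma_1=0$, then
$\Lambda_\chi=\C[\Gamma]$. Otherwise the Novikov ring of $\Gamma_1$ is a complete
non-archimedean field $L$, and $L[\Gamma_0]$ is flat over $\C[\Gamma]$. The ring
$\Lambda_\chi$ is the affinoid algebra of the unit torus in
$\operatorname{Spec}L[\Gamma_0]$. It is Noetherian and has the same completed local
rings as $L[\Gamma_0]$ at its maximal ideals \cite[Ch.~6, 7]{BGR}. So it is flat
over $L[\Gamma_0]$.

By Proposition~\ref{model}(2) we now have
$H_k(C)\otimes\Lambda_\chi\simeq V\otimes\Lambda_\chi$. Write $v_j$ as a
$\Lambda_\chi$-linear combination of elements of $H_k(C)$, and truncate the
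coefficients at a high level. This gives a class $z_j\in H_k(C)$ with the same
image as $c_j$ in $H_k(\hX,\wh E\cup\hX(h_\chi>b))$, for some small $b>0$. After
subdivision, $z_j$ is represented by $c_j+c_j'$ with $c'_j\subset\hX(h_\chi>b)$.
Since $c_j'$ is compact, (1) holds for $J$ small.

The complex $C\otimes\Lambda_\chi$ has free homology, so it splits. For each
differential of $C$, the minors of size equal to its rank therefore generate the
unit ideal of $\Lambda_\chi$. Truncating again, the ideal which they generate in
$\C[\Gamma]$ contains an element $1+\sum a_\gamma q^\gamma$ with all
$h_\chi(\gamma)>0$. This element does not vanish at small $t$ with $\arg t$ near
$\chi$. At such $t$ all differentials have their generic rank, which gives (2).
\end{proof}

Call $\psi$ \emph{generic} if $h_\psi$ is injective on $\Gamma$. This excludes
countably many directions. For generic $\psi$, the ring $\Lambda_\psi$ is a field
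containing the fraction field $K$ of $\C[\Gamma]$. The expansion of an element of
$K$ is obtained from a geometric series. So it converges absolutely for small $t$
with $\arg t=\psi$.

Cover the \emph{closed} interval $[-\pi/2,\pi/2]$ by intervals from
Lemma~\ref{finite}. We get
$$-\pi/2=\psi_0<\psi_1<\dots<\psi_s=\pi/2,\qquad[\psi_{a-1},\psi_a]\subset J_a,$$
with $\psi_1,\dots,\psi_{s-1}$ generic. Let $\chi_a\in[-\pi/2,\pi/2]$, $E_a$, $C_a$
and the row $z^a=(z_1^a,\dots,z^a_\mu)$ be the corresponding data. Put
$J_a^\circ=J_a\cap(-\pi/2,\pi/2)$.

Let $M_a=\sum_\gamma M_a(\gamma)q^\gamma$ be the matrix with columns
$\kappa(z^a_j)$. By Lemma~\ref{indep} it is a single formal series, which lies in
$\Lambda_\psi$ for all $\psi\in J^\circ_a$. By Lemma~\ref{finite}(1),
\begin{equation}\label{support}
\text{every exponent $\gamma$ of $M_a-1$ has $h_\psi(\gamma)>0$ for all
$\psi\in J_a^\circ$}.
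\end{equation}
In particular $M_a$ is invertible over these $\Lambda_\psi$. By
Proposition~\ref{model}, the space $H\otimes K=H_k(C_a)\otimes K$ has dimension
$\mu$, so each $z^a$ is a basis of it. Write $z^{a+1}=z^a(1+g_a)$, where $g_a$ is a
matrix over $K$. Applying $\kappa$ gives
\begin{equation}\label{jump}
M_{a+1}-M_a=M_ag_a\quad\text{over $\Lambda_{\psi_a}$},\qquad 1\le a<s .
\end{equation}
By \eqref{support}, all exponents of $g_a$ satisfy $h_{\psi_a}(\gamma)>0$.

We come to the main estimate.

\begin{prop}\label{conv}
The series $M_a$ converges absolutely at $t$ if $\arg t\in[\psi_{a-1},\psi_a]$ and
$\re(1/t)$ is sufficiently large.
\end{prop}

\begin{proof}
Let $\psi$ tend to $\mp\pi/2$ in \eqref{support}. We see that $M_1(\gamma)=0$ for
$\im\gamma>0$, and that $M_s(\gamma)=0$ for $\im\gamma<0$. Let $\Pi_\pm$ be the
projection onto the terms with $\pm\im\gamma>0$. As $\Gamma\cap\R=\{0\}$, summing
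\eqref{jump} gives the coefficientwise identity
\begin{equation}\label{WH}
M_a-1=\Pi_+\sum_{b<a}M_bg_b-\Pi_-\sum_{b\ge a}M_bg_b ,
\end{equation}
where $b$ runs through $1,\dots,s-1$.

For $A>0$ and $|\psi|<\pi/2$ put $w_\psi(\gamma)=A(\re\gamma+\tan\psi\,\im\gamma)$.
This is $\re(\gamma/t)$ at the point with $\arg t=\psi$ and $\re(1/t)=A$. Using the
operator norm on matrices, define
$$\|M\|_{\psi,L}=\sum_{w_\psi(\gamma)\le L}|M(\gamma)|\,e^{-w_\psi(\gamma)},
\qquad 0<L\le\infty .$$
Each $g_b$ is rational, with exponents in $\{h_{\psi_b}>0\}$. So for large $A$,
$$\sum_b\|g_b\|_{\psi_b,\infty}\le1/2 .$$

Let $\psi\in[\psi_{a-1},\psi_a]$ with $|\psi|<\pi/2$. If $\im\gamma>0$ and $b<a$,
or if $\im\gamma<0$ and $b\ge a$, then $w_\psi(\gamma)\ge w_{\psi_b}(\gamma)$.
Moreover $w_{\psi_b}\ge0$ on the exponents of both $M_b$ and $g_b$. So \eqref{WH}
gives
$$\|M_a-1\|_{\psi,L}\ \le\ \sum_b\|M_bg_b\|_{\psi_b,L}\ \le\ \frac{m_L}2,
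\qquad m_L=\max_b\|M_b\|_{\psi_b,L}.$$
For $L<\infty$ the number $m_L$ is finite, because $M_b$ is a Novikov series in
the direction $\psi_b$. Taking $\psi=\psi_a$ for $a<s$, we get $m_L\le1+m_L/2$, so
$m_L\le2$. Letting $L\to\infty$ yields $\|M_a-1\|_{\psi,\infty}\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The sector of the theorem is covered by finitely many sectors $\arg t\in J'$, with
$J'$ a compact subinterval of some $J_a^\circ$. We fix one of them. The functions
$I(\omega,t)$ constructed on these sectors will glue by uniqueness.

(1) Let $z\in H_k(C_a)$ and let $\psi\in J_a^\circ$ be generic. Choose $b$ with
$\psi\in[\psi_{b-1},\psi_b]$. In $H\otimes K$, the class $z$ is a $K$-linear
combination of the $z^b_j$. By Proposition~\ref{conv}, the series $\kappa(z)$
therefore converges absolutely for small $t$ on the ray $\psi$.

Take two such rays enclosing $J'$. By Lemma~\ref{indep}, the series is the same on
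both. For $\arg t\in J'$, the point $1/t$ is a convex combination of points $1/t'$
and $1/t''$, where $t'$ and $t''$ lie on these rays and have modulus comparable to
$|t|$. Then
$$|e^{-\gamma/t}|\le|e^{-\gamma/t'}|+|e^{-\gamma/t''}| .$$
So $\kappa_t(z)$ converges absolutely and locally uniformly for small $t$ with
$\arg t\in J'$. The bound on $|t|$ is independent of $z$, since $H_k(C_a)$ is
finitely generated. The same inequality and \eqref{support} give
\begin{equation}\label{small}
M_a(t)=1+O(e^{-c/|t|}).
\end{equation}
Hence $\kappa_t:H_k(C_a)\otimes\C_t\to V$ is surjective. By Lemma~\ref{finite}(2)
it is an isomorphism $H_k(C_a\otimes\C_t)\to V$. If $c_i/t\notin\Z$ along
$D_{\log}$, then $\Delta$ does not vanish at $t$. In this case the source is
$H_k^{\rm rd}(t)$, by Proposition~\ref{model}(1).

(2) We first extend the periods from $H$ to $H_k(C_a)$. Let $\phi_\tau$ be the flow
of $\xi=\xi_{\chi_a}$. On $\wh E_a$ one has $F\circ\phi_\tau=F+\tau e^{i\chi_a}$. In
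logarithmic coordinates, the coefficients of $\xi$ have bounded derivatives of all
orders. The coefficients of $\omega$ and their derivatives are $O(|s_P|^{-n})$,
where $s_P$ is the canonical section of $\mathcal O(P)$. So $\phi_\tau^*\omega$ and
its first derivatives grow at most exponentially in $\tau$, at a rate independent
of $\omega$. For small $t$, the integral
$$\beta=-\int_0^\infty e^{-\tau e^{i\chi_a}/t}\,\iota_\xi\phi_\tau^*\omega\;d\tau$$
thus defines a $C^1$-form of moderate growth on $E_a$. It is holomorphic in $t$,
and on compact sets it is bounded by a power of $1/|t|$. Cartan's formula gives
$d(e^{-F/t}\beta)=e^{-F/t}\omega$. For a relative cycle $c$ of $(\hX,\wh E_a)$ put
\begin{equation}\label{period}
\operatorname{per}_t(c)=\int_ce^{-F/t}\omega-\int_{\partial c}e^{-F/t}\beta .
\end{equation}
This is a $\C[\Gamma]$-linear map $H_k(C_a)\to\C_t$. The end of a rapid decay cycle
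lies in $\wh E_a$. By Stokes' theorem, \eqref{period} therefore restricts to the
usual period on $H$.

Let $P_a(t)$ be the row with entries $\operatorname{per}_t(z^a_j)$, and define
$$I(\omega,t)=P_a(t)\,M_a(t)^{-1}.$$
For $z\in H$ there are $0\ne p\in\C[\Gamma]$ and a column $y$ over $\C[\Gamma]$ with
$pz=z^ay$ in $H_k(C_a)$. Then
$$p(t)\operatorname{per}_t(z)=P_a(t)y(t),\qquad p(t)\kappa_t(z)=M_a(t)y(t).$$
Since $p(t)$ is not identically zero, we get
$\operatorname{per}_t(z)=I(\omega,t)\kappa_t(z)$. Uniqueness holds because
$\kappa_t(H)=V$ for a dense set of $t$.

(3) The chains $c_j'$ and $\partial(c_j+c'_j)$ of Lemma~\ref{finite} are compact
and lie in $\hX(h_\psi>0)$ for all $\psi\in J'$. So \eqref{period} gives
$$\operatorname{per}_t(z_j^a)=\int_{c_j}e^{-f/t}\omega+O(e^{-c/|t|}).$$
We can move the boundary of $c_j$ along the circle from $\delta e^{i\chi_a}$ to
$\delta$. This changes the integral by an exponentially small term, because
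$h_\psi>0$ on that arc for $\psi\in J'$. By Stokes' theorem, the same holds for any
change of the representing chain, and for any decrease of $\delta$. As $\delta$
can be taken arbitrarily small, $P_a(t)=O(e^{\varepsilon/|t|})$ for every
$\varepsilon>0$. Together with \eqref{small} this gives, for a smaller $c>0$,
$$\langle I(\omega,t),v_j\rangle=\int_{c_{v_j}}e^{-f/t}\omega+O(e^{-c/|t|}).
\qedhere$$
\end{proof}

\section{Comparison for Hodge cohomology}

It remains to prove Theorem~\ref{degen}. Put
$$\mathcal K=(\Omega^\bullet_{\bX}(\log D)(\bullet P),\alpha\wedge).$$
By the universal coefficient sequence at $t=0$, it suffices to show for all $k$
that
\begin{equation}\label{two}
\operatorname{rank}\mathcal H^k=\mu_k\qquad\text{and}\qquad
\dim\mathbb H^k(\bX,\mathcal K)\le\mu_k .
\end{equation}

For general $t$, the complex $(\Omega^\bullet(\log D)(\bullet P),d-\alpha/t)$ is
quasi-isomorphic to $(\Omega^\bullet(*D),d-\alpha/t)$. To check this, first raise
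the pole orders along $D_v$. Each quotient is the Koszul complex of a nowhere
vanishing section. Then raise the pole orders along the other $D_i$. By Cartan's
formula, multiplication by $j+c_i/t\neq0$ is null-homotopic on the $j$-th quotient,
for $j\ge1$.

By \cite{Hi}, the algebraic de Rham cohomology of a flat connection is dual to its
rapid decay homology. So Theorem~\ref{main}(1) gives the equality in \eqref{two}.

For the inequality we use the $V$-filtration, as in Sabbah's treatment of the exact
case \cite{Sab}. The passage from strict specializability to graded relative de
Rham complexes is also carried out in \cite[\S2]{Sch}.

The complex $\mathcal K$ is acyclic outside $Z$, so we work on $U$. Let
$\mathcal M=\mathcal O_U(*D)$, with its Hodge filtration
$F_p\mathcal M=F_p\mathcal D_U\cdot\mathcal O_U(D)$. Let
$\mathcal M_f=\mathcal M[\partial_s]$ be its direct image under the graph embedding
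$s=f$, with $F_p\mathcal M_f=\sum_iF_{p-i}\mathcal M\,\partial_s^i$. We write $\DR$
for the de Rham complex in the directions of $U$, placed in degrees $0,\dots,n$.

We have $\gr^F_p\mathcal M_f=\bigoplus_{j\le p}\gr_j^F\mathcal M$, and
$\gr^F_j\DR(\mathcal M)$ is acyclic for large $j$. So for $p\gg0$ the complex
$\gr_p^F\DR(\mathcal M_f)$ computes the derived restriction of
$\Omega^n_U\otimes\gr^F\mathcal M$ to the graph of $df$ in $T^*U$, shifted by $-n$.
Now $\gr^F\mathcal M$ is the twist by $\mathcal O(D)$ of the complete intersection
defined by the symbols of the logarithmic vector fields. Its Koszul resolution
gives
$$\gr^F_p\DR(\mathcal M_f)\simeq\mathcal K|U\qquad(p\gg0).$$

Let $V_\bullet$ be the increasing Kashiwara--Malgrange filtration of $\mathcal M_f$
along $s=0$. Since $\mathcal M$ underlies a mixed Hodge module, there are
isomorphisms \cite[3.2.1]{Sa1}, \cite{Sa2}
\begin{align*}
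s&:F_pV_\beta\to F_pV_{\beta-1}&&(\beta<0),\\
\partial_s&:F_p\gr^V_\beta\to F_{p+1}\gr^V_{\beta+1}&&(\beta>-1),
\end{align*}
and the induced filtrations on the $\gr^V_\beta$ are good.

By the first isomorphism, $s$ acts injectively on the coherent complex
$\gr_p^F\DR(V_{-1})$, with cokernel $\gr^F_p\DR(V_{-1}/V_{-2})$. For $p\gg0$ this
cokernel is acyclic near the compact set $Z$. By Nakayama's lemma, so is
$\gr^F_p\DR(V_{-1})$.

By the second isomorphism, $\gr^F_p\DR(\mathcal M_f/V_{-1})$ has, near $Z$, a finite
filtration. The sum of its graded pieces is
$$\bigoplus_{j\le p}\gr^F_j\DR(\phi_f\mathcal M),\qquad
\phi_f\mathcal M=\bigoplus_{-1<\beta\le0}\gr^V_\beta\mathcal M_f .$$
The vanishing cycle module $\phi_f\mathcal M$ is supported on $Z$. It extends by
zero to a graded polarizable mixed Hodge module on the projective manifold $\bX$.
The Hodge spectral sequence of such a module degenerates at $E_1$
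\cite[Thm.~2.14]{Sa2}. Therefore
$$\dim\mathbb H^k(\bX,\mathcal K)\le
\sum_j\dim\mathbb H^k\big(Z,\gr^F_j\DR(\phi_f\mathcal M)\big)
=\dim\mathbb H^k\big(Z,\DR(\phi_f\mathcal M)\big).$$
The last group is the cohomology of the Milnor tube $N$ relative to a nearby fibre,
which has dimension $\mu_k$. This proves \eqref{two} and Theorem~\ref{degen}.
\hfill$\Box$

\end{document}
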